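\documentclass[nofootinbib,notitlepage]{revtex4-1}
\usepackage{amsmath,amsthm,amssymb,bbm}

\def\FF{\mathbbm{F}}
\def\CC{\mathbbm{C}}
\def\EE{\mathbbm{E}}
\def\Id{\mathbbm{1}}
\def\HH{\mathcal{H}}
\def\Cl{\mathrm{Cl}}
\def\Haar{\mathrm{Haar}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Unitary $t$-designs arise from linearly many non-Clifford gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an $n$-qubit circuit in which uniformly random Clifford unitaries alternate with $k$ copies of a fixed single-qubit non-Clifford gate.
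Such circuits are known to form approximate unitary $t$-designs once $k$ is of order $t^4\log^2 t$, independently of $n$.
Other constructions lower the number of non-Clifford gates to about $t^2$, while the known lower bound is linear in $t$.
Here, we close this gap.
For every non-Clifford gate, $k=O(t+\log(1/\eps))$ gates make the circuit $\eps$-indistinguishable from a Haar random unitary in any experiment with $t$ queries, even adaptive ones.
The result holds as soon as $n$ exceeds a constant multiple of $t+\log(1/\eps)$, and the dependence of $k$ on both $t$ and $\eps$ is optimal.
The proof treats the span of the self-orthogonal CSS codes separately from its complement.
On both spaces, the problem reduces to a classical fact: a binary matrix that nearly preserves biased noise is a low-rank perturbation of a permutation.
As a consequence, there are approximate $O(\log n)$-designs that can be simulated classically in polynomial time.
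\end{abstract}

\maketitle

\section{Introduction and summary of results}

A \emph{unitary $t$-design} is a distribution on the unitary group that cannot be told apart from the Haar measure with $t$ uses of the unitary.
Designs take the place of Haar random unitaries in benchmarking, decoupling and cryptography.
The $n$-qubit \emph{Clifford group} $\Cl_n$ is a $3$-design but not a $4$-design \cite{webb,zhu}.
Clifford gates are cheap in fault-tolerant architectures and other gates are expensive, so one would like to know how many non-Clifford gates a $t$-design requires.

The standard model for this question is the following.
Fix a probability measure $\nu$ on $U(2)$, for example the point mass at the $T$ gate.
The \emph{$\nu$-interleaved Clifford circuit of depth $k$} is
\begin{align}\label{eqn:circuit}
  U=C_kK_kC_{k-1}\cdots C_1K_1C_0 .
\end{align}
Here, the $C_a\in\Cl_n$ are uniformly random, the $K_a$ are drawn from $\nu$ and act on the first qubit, and all choices are independent.
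We write $\mu_k$ for the law of $U$.
To any distribution $\mu$ of unitaries, one associates the channel
\begin{align*}
  \Phi_\mu(\rho)=\EE_{U\sim\mu}\,U^{\otimes t}\rho\,U^{\dagger\otimes t}.
\end{align*}
Haferkamp, Montealegre-Mora, Heinrich, Eisert, Gross and Roth found that the required depth does not grow with $n$:

\begin{theorem}[\cite{homeopathy}]\label{thm:homeopathy}
Let $K$ be non-Clifford and let $\nu$ be uniform on $\{K,K^\dagger,\Id\}$.
There is a constant $C_K$ such that $\|\Phi_{\mu_k}-\Phi_\Haar\|_\diamond\le\eps$ whenever $k\ge C_K\log^2(t)\,(t^4+t\log(1/\eps))$ and $n\ge C_Kt^2$.
\end{theorem}

They raised the possibility that a depth linear in $t$ suffices.
For Haar random single-qubit gates, Ref.~\cite{cost} showed that $O(t^2+\log(1/\eps))$ gates produce a \emph{state} design, and that the frame potential needs $t^2$ gates to converge, up to logarithms.
Bittel and Leone \cite{adaptive} used a different ensemble to obtain unitary designs with $\tilde O(t^2)$ non-Clifford gates, secure against adaptive queries.
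They also proved a lower bound $\Omega(t)$, and pointed out the remaining gap.
They could close it, up to logarithms, only for computationally bounded observers and under cryptographic assumptions.

We show that the linear bound is the true one, and that the circuits \eqref{eqn:circuit} attain it for every choice of gate.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume that $\nu$ gives positive weight to the non-Clifford gates.
There is a constant $C_\nu$ such that for all $t\ge1$, all $\eps\in(0,1)$ and all
\begin{align*}
  k,\,n\ \ge\ C_\nu\big(t+\log(1/\eps)\big),
\end{align*}
the map $\Phi_{\mu_k}-(1-\eps)\Phi_\Haar$ is completely positive.
\end{theorem}

The conclusion is one of the two inequalities that define a design with \emph{relative} error.
The two together require a number of non-Clifford gates that grows with $n$ \cite{cost,optimalT}.
For indistinguishability, however, one of them is enough, just as in the coefficient-$H$ method of classical cryptography \cite{patarin}.

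\begin{corollary}\label{cor:adaptive}
Under the assumptions of Theorem~\ref{thm:main}, no quantum algorithm making $t$ adaptive queries to $U$ distinguishes $\mu_k$ from the Haar measure with advantage larger than $\eps$.
In particular, $\|\Phi_{\mu_k}-\Phi_\Haar\|_\diamond\le2\eps$.
\end{corollary}

No ensemble of circuits does better by more than a constant factor, even if it only has to produce a state design.

\begin{theorem}\label{thm:lower}
Let $t\ge6$, $\eps\le1/2$ and $n\ge2t+\log_2(1/\eps)$.
Let $U$ be a random circuit made of Clifford gates and at most $k$ other single-qubit gates.
If the average of $t$ copies of $U|0\rangle$ is within trace distance $\eps$ of its Haar value, then
\begin{align*}
  k\ge \tfrac14t-O\big(\sqrt{t\log t}\big)
  \qquad\text{and}\qquad
  k\ge\tfrac12\log_2(1/\eps)-O(1).
\end{align*}
Both bounds double if the non-Clifford gates are $T$ gates.
\end{theorem}

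The linear order in the first bound is due to Ref.~\cite{adaptive}, where an efficient test gives the constant $1/12$ (see also \cite{grewal,dujmovic}).
We improve the constant using a test that is not claimed to be efficient.

For $t=O(\log n)$ and $\eps=1/\mathrm{poly}(n)$, the Main Theorem allows $k=O(\log n)$.
Then $U$ is a linear combination of $4^k=\mathrm{poly}(n)$ Clifford unitaries, and it can be simulated classically in polynomial time \cite{bravyi}.
Theorem~\ref{thm:homeopathy} gives quasi-polynomial time, and Ref.~\cite{homeopathy} anticipated that linear scaling would lead to this improvement.

Several other works are closely related.
Shallow circuits with few non-Clifford gates are studied in Ref.~\cite{zhang}, and structured relative-error designs with optimal $T$-count in Ref.~\cite{optimalT}.
The recent preprint \cite{weingarten} applies the Clifford--Weingarten calculus to interleaved circuits with gates drawn from a continuous group.
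We do not use it, and we do not attempt a comparison for those particular measures $\nu$.
To our knowledge, no linear bound for the circuits \eqref{eqn:circuit} was known for a fixed gate, or against adaptive queries.

Our proof takes the description of the Clifford commutant from Gross, Nezami and Walter \cite{gnw}.
It also uses the splitting of a tensor power into the span of the \emph{self-orthogonal Calderbank-Shor-Steane (CSS) codes} and a complement, on which the Clifford group is dual to an orthogonal group.
This splitting comes from the theory of rank of Gurevich and Howe \cite{gh} and from its description in terms of codes by Montealegre-Mora and Gross \cite{mg,mg2}.
To these tools we add a rigidity estimate for binary matrices (Lemmas~\ref{lem:decay} and \ref{lem:count}).
The commutant has $2^{\Theta(t^2)}$ basis elements, so any argument that damps each of them by a constant factor per gate needs order $t^2$ gates.
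We show instead that the elements damped at rate $r$ number only $t!\,2^{O(rt)}$.

Section~\ref{sec:background} fixes notation and recalls the commutant.
The Main Theorem is proved in Sec.~\ref{sec:main} and the lower bound in Sec.~\ref{sec:lower}.

\section{Technical background}\label{sec:background}

\subsection{General notation}

Let $\HH=(\CC^2)^{\otimes n}$ and $D=2^n$.
We write $\langle A,B\rangle=\tr A^\dagger B$, with norm $\|\cdot\|_2$, and $\|\cdot\|$ for the operator norm.
Constants in $O(\cdot)$ are absolute from here on, and an operator is $O(x)$ if its operator norm is.
The group $\Cl_n$ is generated by the Hadamard, phase and CNOT gates.
A gate is \emph{non-Clifford} if it is not a scalar multiple of a Clifford gate.

A \emph{Pauli operator} is a tensor product of $\Id,X,Y,Z$ with a sign.
Dropping the sign gives its \emph{label}, an element of $\FF_2^{2n}$.
We set $[P,Q]=0$ if the Pauli operators $P,Q$ commute, and $[P,Q]=1$ otherwise.
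For $v\in\FF_2^t$, of Hamming weight $|v|$, put
\begin{align*}
  P^v=P^{v_1}\otimes\dots\otimes P^{v_t}.
\end{align*}
We will repeatedly use that there are at most $2^{j(a+b)}$ binary $a\times b$ matrices of rank $j$.

For an operator $A$ on $\HH^{\otimes t}$, define
\begin{align*}
  J_\mu(A)=\EE_{U\sim\mu}\,\big|\langle A,U^{\otimes t}\rangle\big|^2 .
\end{align*}
This is the quadratic form of the Choi matrix of $\Phi_\mu$.
The Main Theorem thus asserts that $J_{\mu_k}\ge(1-\eps)J_\Haar$.
Call $A$ \emph{symmetric} if it commutes with the permutations of the $t$ factors.
Since $U^{\otimes t}$ is symmetric, it suffices to consider symmetric $A$.

Suppose that a compact group acts on $\bigoplus_i S_i\otimes V_i$ through inequivalent irreducible representations $V_i$.
If $A_{ii}$ are the diagonal blocks of $A$, Schur orthogonality reads
\begin{align}\label{eqn:schur}
  \EE_g\,|\langle A,g\rangle|^2=\sum_i\frac{\|\tr_{S_i}A_{ii}\|_2^2}{\dim V_i}.
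\end{align}
For $U(D)$ acting on $\HH^{\otimes t}$ with $D>t$, the hook content formula gives $\dim V_i/\dim S_i\ge(D-t)^t/t!$.
As $\|\tr_{S_i}A_{ii}\|_2^2\le\dim S_i\,\|A_{ii}\|_2^2$, we obtain
\begin{align}\label{eqn:haar}
  (1-t^2/D)\,J_\Haar(A)\le t!\,D^{-t}\,\|A\|_2^2 .
\end{align}

\subsection{Self-orthogonal codes and the Clifford commutant}

A vector $v\in\FF_2^t$ is \emph{isotropic} if $|v|\equiv0\bmod 4$, and a subspace is isotropic if all its elements are.
Let $O_t\subset\GL_t(\FF_2)$ be the group of matrices that preserve weights modulo $4$.
It contains the permutation group $S_t$.
Label the computational basis of $\HH^{\otimes t}$ by matrices $F\in\FF_2^{t\times n}$ and set $R(O)|F\rangle=|OF\rangle$.
The unitaries $R(O)$ commute with $C^{\otimes t}$ for all $C\in\Cl_n$ and all $n$ \cite{gnw}.
They satisfy
\begin{align}\label{eqn:covariance}
  R(O)\,P^v\,R(O)^\dagger=P^{Ov}.
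\end{align}
Indeed, this is clear for $P=\pm\Id$ and for $X$ on the first qubit, and every other Pauli operator is Clifford conjugate to the latter.

Let $P$ be a uniformly random Pauli operator.
If $|v|$ is odd, then $\EE P^v=0$.
Otherwise,
\begin{align*}
  \EE P^v=\Big(\tfrac14\big(\Id+X^v+Z^v+i^{|v|}X^vZ^v\big)\Big)^{\otimes n}.
\end{align*}
For $|v|\equiv2\bmod4$, the eigenvalues of this operator are $\pm1/D$.
For isotropic $v$, it is the projector $\Pi_v$ onto the vectors fixed by all $P^v$.
Thus $\Pi_0=\Id$.
We set $\Pi_v=0$ if $v$ is not isotropic, so that
\begin{align}\label{eqn:single pauli}
  \|\EE P^v-\Pi_v\|\le1/D\qquad\text{for all }v.
\end{align}

Let $v,w$ be isotropic.
If $v\cdot w=0$, then $v+w$ is isotropic, $\Pi_v$ and $\Pi_w$ commute, and $\Pi_v\Pi_w\le\Pi_{v+w}$.
If $v\cdot w=1$, then $\Pi_vP^w\Pi_v=0$ for $P\ne\pm\Id$.
In that case $\Pi_v\Pi_w\Pi_v=D^{-2}\Pi_v$, and therefore
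\begin{align}\label{eqn:angle}
  \|\Pi_v\Pi_w\|=1/D .
\end{align}

An isotropic subspace $N$ defines a tensor power of a self-orthogonal CSS code, with projector
\begin{align*}
  \Pi_N=\prod_{v\in N}\Pi_v=p_N^{\otimes n},
  \qquad
  p_N=|N|^{-2}\sum_{x,z\in N}X^xZ^z .
\end{align*}

\begin{theorem}[{\cite{gnw}; in this form, see \cite[Sec.~II B]{homeopathy}}]\label{thm:gnw}
For $n\ge t-1$, the commutant of $\{C^{\otimes t}\,|\,C\in\Cl_n\}$ is spanned by the operators $R(O)\Pi_N$, with $O\in O_t$ and $N\subset\FF_2^t$ isotropic.
\end{theorem}

\subsection{The complement of the codes}

Assume that $D\ge2\cdot4^t$.
Define
\begin{align*}
  \Lambda=\sum_{v\ne0}\Pi_v,
\end{align*}
and let $\Pi$ be the projector onto $\ker\Lambda$.
Both operators commute with the Clifford group and with $O_t$.
Since $\Pi\,\Pi_N=0$ for $N\ne0$, Theorem~\ref{thm:gnw} shows that $\Pi$ is central in the commutant, and that the commutant on its range is spanned by $O_t$.
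Hence
\begin{align}\label{eqn:duality}
  \Pi\,\HH^{\otimes t}\simeq\bigoplus_\tau\tau\otimes\theta_\tau ,
\end{align}
where the $\tau$ are inequivalent irreducible representations of $O_t$, and the $\theta_\tau$ are inequivalent irreducible representations of $\Cl_n$.
None of the $\theta_\tau$ occurs in $\ker\Pi$.

We have $\tr R(O)=D^{t-\rank(O-\Id)}$.
By character theory, the multiplicity $m_\tau$ of $\tau$ in all of $\HH^{\otimes t}$ therefore obeys
\begin{align}\label{eqn:multiplicity}
  m_\tau\le\frac{\dim\tau}{|O_t|}\,D^t\sum_{j\ge0}\Big(\frac{4^t}{D}\Big)^j
  \le\Big(1+\frac{2\cdot4^t}{D}\Big)\frac{D^t\dim\tau}{|O_t|}.
\end{align}

The next lemma lets us replace $\Pi$ by the more explicit $\Lambda$.
Its proof is the anticommutator argument of Ref.~\cite{fnw}.

\begin{lemma}\label{lem:gap}
It holds that $\Id-\Pi\le2\Lambda$.
\end{lemma}

\begin{proof}
Let $v\neq w$ be non-zero and isotropic.
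If $v\cdot w=0$, then $\Pi_v\Pi_w\ge0$.
If $v\cdot w=1$, then Eq.~\eqref{eqn:angle} gives $|\langle\Pi_v\psi,\Pi_w\psi\rangle|\le\|\Pi_v\psi\|\,\|\Pi_w\psi\|/D$ for every vector $\psi$.
In both cases, $\Pi_v\Pi_w+\Pi_w\Pi_v\ge-(\Pi_v+\Pi_w)/D$.
Summing over pairs, we get $\Lambda^2\ge(1-2^t/D)\Lambda\ge\Lambda/2$.
So the non-zero eigenvalues of $\Lambda$ are at least $1/2$.
\end{proof}

\begin{lemma}\label{lem:clifford average}
If $B=\Pi B$, then
\begin{align*}
  \EE_{C\in\Cl_n}\big|\langle B,C^{\otimes t}\rangle\big|^2
  \ge\frac{D^{-t}}{1+2\cdot4^t/D}\sum_{O\in O_t}\tr\big(R(O)BR(O)^\dagger\,(\Id-2\Lambda)\,B^\dagger\big).
\end{align*}
\end{lemma}

\begin{proof}
The left-hand side is unchanged if $B$ is replaced by $B\Pi=\Pi B\Pi$.
Let $B_\tau$ be the partial trace over $\tau$ of the $\tau$-th diagonal block of $B\Pi$ in Eq.~\eqref{eqn:duality}.
By Eq.~\eqref{eqn:schur}, the left-hand side equals $\sum_\tau\|B_\tau\|_2^2/\dim\theta_\tau$.

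Let $\hat B$ be the average of $R(O)BR(O)^\dagger$ over $O_t$.
Then $\hat B\Pi=\bigoplus_\tau\Id\otimes B_\tau/\dim\tau$, so that $\|\hat B\Pi\|_2^2=\sum_\tau\|B_\tau\|_2^2/\dim\tau$.
Because $\dim\theta_\tau\le m_\tau$, Eq.~\eqref{eqn:multiplicity} bounds the left-hand side from below by
\begin{align*}
  \frac{D^{-t}\,|O_t|}{1+2\cdot4^t/D}\,\tr\big(\hat B\,\Pi\,\hat B^\dagger\big).
\end{align*}
Now use $\Pi\ge\Id-2\Lambda$.
As $\hat B(\Id-2\Lambda)$ commutes with $O_t$, the factor $\hat B^\dagger$ can then be replaced by $B^\dagger$.
\end{proof}

\subsection{The Pauli expansion of a circuit}\label{sec:expansion}

Write a single-qubit gate as $K=\sum_{x,z\in\FF_2}\kappa(x,z)X^xZ^z$.
Then $p_K=|\kappa|^2$ is a probability distribution on $\FF_2^2$.
For a matrix $\xi\in\FF_2^{t\times2}$ with columns $x,z$, put $\alpha_K(\xi)=\prod_{i=1}^t\kappa(x_i,z_i)$.
Thus $|\alpha_K|^2$ is the law of a matrix whose rows are independent with distribution $p_K$.

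Consider the circuit \eqref{eqn:circuit} of depth $\ell$, with the gates $K_1,\dots,K_\ell$ held fixed.
The products $G_a=C_{a-1}\cdots C_0$ are independent and uniform.
We have $U=CV_\ell\cdots V_1$, where $C=G_{\ell+1}$ and $V_a=G_a^\dagger K_aG_a$.
Conjugation by $G_a$ takes $X$ and $Z$ on the first qubit to a uniformly random anticommuting pair $(P_a,Q_a)$ of Pauli operators.
Hence
\begin{align}\label{eqn:expansion}
  U^{\otimes t}=C^{\otimes t}W,
  \qquad
  W=\sum_{\xi\in\FF_2^{t\times2\ell}}\alpha(\xi)W_\xi,
  \qquad
  W_\xi=P_\ell^{x_\ell}Q_\ell^{z_\ell}\cdots P_1^{x_1}Q_1^{z_1}.
\end{align}
Here, $x_1,z_1,\dots,x_\ell,z_\ell$ are the columns of $\xi$, and $\alpha(\xi)=\prod_a\alpha_{K_a}(x_a,z_a)$.
By Eq.~\eqref{eqn:covariance}, $R(O)W_\xi R(O)^\dagger=W_{O\xi}$.
Relative to two independent uniform Pauli operators, each pair $(P_a,Q_a)$ has density
\begin{align}\label{eqn:density}
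  \frac{1-(-1)^{[P_a,Q_a]}}{1-D^{-2}} .
\end{align}

\section{Convergence at linear depth}\label{sec:main}

\subsection{Informal outline of the main proof}

The commutant of the unitary group is spanned by $S_t$.
Theorem~\ref{thm:gnw} lists two further kinds of operators, and the non-Clifford gates have to suppress both.

The first kind are the elements of $O_t\setminus S_t$.
By Eq.~\eqref{eqn:expansion}, a gate $K$ damps $R(O)$ at least by the overlap of $|\alpha_K(\xi)|$ with $|\alpha_K(O\xi)|$.
This is a classical quantity: it measures how well $O$ preserves a string of independent biased bits.
Adding two such bits reduces their bias, so the overlap decays exponentially in the number $r$ of independent additions that $O$ performs.
Only $t!\,2^{O(rt)}$ matrices have a given value of $r$, and therefore $O(t)$ gates suppress all of them at once.
This gives the right moments on the range of $\Pi$ (Proposition~\ref{prop:middle}).

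The second kind are the code projectors.
They cannot be ignored, because an observer is free to prepare a state in a code.
On such a state, $\Lambda$ essentially counts the non-zero vectors of $N$.
We show that each gate shrinks this count by a constant factor on average, so that $O(t)$ gates move every state into the range of $\Pi$ (Proposition~\ref{prop:escape}).

To combine the two statements, we cut the circuit into three parts.
The outer parts remove the codes from the input and the output, and the middle part supplies the moments.

\subsection{Linear maps that nearly preserve biased noise}

\begin{definition}
The \emph{double rank} $r(M)$ of $M\in\GL_t(\FF_2)$ is the largest $r$ for which some $r$ rows of $M$ contain two invertible $r\times r$ submatrices on disjoint sets of columns.
\end{definition}

Thus $r(M)=0$ exactly when no row has two non-zero entries, i.e.\ when $M\in S_t$.

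\begin{lemma}\label{lem:decay}
There is a measurable function $\gamma:U(2)\to[0,1]$, with $\gamma(K^\dagger)=\gamma(K)$ and with $\gamma(K)<1$ for non-Clifford $K$, such that
\begin{align}\label{eqn:overlap}
  \sum_{\xi\in\FF_2^{t\times2}}|\alpha_K(\xi)|\,|\alpha_K(M\xi+\zeta)|\le\gamma(K)^{r(M)}
\end{align}
for all $t$, all $M\in\GL_t(\FF_2)$ and all $\zeta\in\FF_2^{t\times2}$.
\end{lemma}

The proof uses hypercontractivity to obtain a R\'enyi version of the entropy increase described by Wyner and Ziv \cite{wynerziv}.
We need it in the following form \cite{bonami,odonnell}.
Let $T_\lambda$ be the operator on functions on $\FF_2^r$ that flips each bit independently with probability $(1-\lambda)/2$.
Then $\|T_\lambda f\|_{1+s}\le\|f\|_{1+\lambda^2s}$ for $s>0$ and $|\lambda|\le1$, where norms refer to the uniform probability measure.

\begin{proof}
Fix a non-zero linear form $\chi$ on $\FF_2^2$, and let $\lambda$ be the expectation of $(-1)^\chi$ under $p_K$.
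The bit $\chi$ has density $f_1(x)=1+\lambda(-1)^x$.
Let $r=r(M)$.

The left-hand side of Eq.~\eqref{eqn:overlap} is the Bhattacharyya coefficient between the laws of $\xi$ and of $M\xi+\zeta$, where $\xi\sim|\alpha_K|^2$.
This coefficient cannot decrease when the same function is applied to both variables.
Apply $\chi$ to each row, and keep only the $r$ rows from the definition of the double rank.
The first variable then has density $f=f_1^{\otimes r}$.
The second one takes the form $M_1u_1+M_2u_2+w$.
Here, $M_1$ and $M_2$ are invertible, $u_1,u_2,w$ are independent, and $u_1,u_2$ have density $f$.
Call its density $g$.

Adding an independent variable does not increase the $(1+s)$-norm of a density, and bijections preserve it.
So $\|g\|_{1+s}$ is at most the norm of the density of $u_1+M_1^{-1}M_2u_2$.
That density is $T_\lambda$ applied to a rearrangement of $f$, whence $\|g\|_{1+s}\le\|f\|_{1+\lambda^2s}$.
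Let $\beta=(1+s)/(1+2s)$.
H\"older's inequality with the conjugate exponents $2\beta$ and $2(1+s)$ gives
\begin{align*}
  \EE\sqrt{fg}\le\|f\|_\beta^{1/2}\,\|g\|_{1+s}^{1/2}
  \le\big(\|f_1\|_\beta\,\|f_1\|_{1+\lambda^2s}\big)^{r/2}.
\end{align*}
Define $\gamma(K)^2$ as the infimum of the last bracket over $\chi$ and $s>0$.
Then Eq.~\eqref{eqn:overlap} holds.
The function $\gamma$ is upper semicontinuous and depends only on $p_K=p_{K^\dagger}$.
Letting $s\to0$ shows that $\gamma\le1$.
More precisely, $\ln\|f_1\|_{1+y}=y\,\EE[f_1\ln f_1]+O(y^2)$, so the logarithm of the bracket is
\begin{align*}
  -s\,(1-\lambda^2)\,\EE[f_1\ln f_1]+O(s^2).
\end{align*}
This is negative for small $s$, provided that $0<|\lambda|<1$.

It remains to find such a $\chi$ for non-Clifford $K$.
The three values of $\lambda$ are $\frac12\tr(\sigma K\sigma K^\dagger)$ for $\sigma=X,Y,Z$.
These are the diagonal entries of the rotation of the Bloch sphere induced by $K$.
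An orthogonal $3\times3$ matrix with diagonal entries in $\{0,\pm1\}$ is a signed permutation matrix.
(If one of them is $\pm1$, this reduces to the $2\times2$ case. If all vanish, orthogonality forces the rows to have disjoint supports.)
Such a rotation comes from a Clifford gate.
\end{proof}

\begin{lemma}\label{lem:count}
For $r\ge1$, at most $t!\,2^{7rt}$ matrices in $\GL_t(\FF_2)$ have double rank $r$.
\end{lemma}

\begin{proof}
Let $r(M)=r$, and choose $r$ rows and column sets $I_1,I_2$ as in the definition.
Let $L_0$ be the span of these rows, let $I=I_1\cup I_2$, and put $L=L_0+\FF_2^I$.
We claim that every row $u$ of $M$ lies in $L+\{0,e_1,\dots,e_t\}$.

For $a=1,2$, there is a unique $w_a\in L_0$ that agrees with $u$ on $I_a$.
If the claim fails for $u$, then each $u+w_a$ has at least two non-zero entries outside $I$.
We can then pick distinct $i_1,i_2\notin I$ with $(u+w_a)_{i_a}=1$.
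Add $u$ to the chosen rows and $i_a$ to $I_a$.
The row operation $u\mapsto u+w_a$ makes the $a$-th enlarged submatrix block triangular, and shows that it is invertible.
This contradicts the maximality of $r$.

There are at most $2^{rt}\cdot2^t$ choices for $L$, and $|L|\le2^{3r}$.
Using $(t+1)^t\le e^t\,t!$, the number of matrices is at most
\begin{align*}
  2^{(r+1)t}\big(2^{3r}(t+1)\big)^t\le t!\,2^{4rt}(2e)^t\le t!\,2^{7rt}.
\end{align*}
\end{proof}

For fixed gates $K_1,\dots,K_\ell$, we set
\begin{align*}
  \Gamma=\prod_{a=1}^\ell\frac{1+\gamma(K_a)}2\ \ge\ \prod_{a=1}^\ell\gamma(K_a).
\end{align*}
Applying Lemma~\ref{lem:decay} to each gate gives, for all $O\in O_t$ and $\zeta\in\FF_2^{t\times2\ell}$,
\begin{align}\label{eqn:product overlap}
  \sum_\eta|\alpha(\eta)|\,|\alpha(O\eta+\zeta)|\le\Gamma^{r(O)}.
\end{align}
If $2^{7t}\Gamma\le1/2$, then Lemma~\ref{lem:count} gives
\begin{align}\label{eqn:sum over O}
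  \sum_{O\in O_t\setminus S_t}\Gamma^{r(O)}\le2\,t!\;2^{7t}\Gamma\le t!\,.
\end{align}

\subsection{Moments on the complement of the codes}

\begin{lemma}\label{lem:words}
Let $\xi,\eta\in\FF_2^{t\times2\ell}$ and let $v$ be isotropic, possibly zero.
Let $j$ be the rank of the $t\times(2\ell+1)$ matrix $(\xi+\eta\,|\,v)$.
Then
\begin{align*}
  \big\|\Pi\;\EE\big[W_\eta^\dagger\,\Pi_v\,W_\xi\big]\big\|\le3^\ell D^{-j}.
\end{align*}
\end{lemma}

\begin{proof}
If a column of $\xi+\eta$ has odd weight, the average over the sign of the corresponding Pauli operator vanishes.
So assume that all columns have even weight.
Signs then play no role.

Write $\Pi_v=\EE P_0^v$, with a further independent Pauli operator $P_0$, and multiply out the $\ell$ densities \eqref{eqn:density}.
This gives $2^\ell$ terms, with coefficients of modulus at most $(4/3)^\ell$.
Each has the form
\begin{align*}
  \EE\Big[\prod_{a\in S}(-1)^{[P_a,Q_a]}\;W_\eta^\dagger P_0^vW_\xi\Big],
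  \qquad S\subset\{1,\dots,\ell\},
\end{align*}
where now all $2\ell+1$ Pauli operators are independent and uniform.
This average factorizes over the $n$ qubits.
It equals $w^{\otimes n}$, where $w$ is the same expression for $n=1$.

By construction, $w^{\otimes n}$ lies in the Clifford commutant for every $n$.
The spanning operators in Theorem~\ref{thm:gnw} are $n$-th tensor powers as well.
Sufficiently high tensor powers of finitely many pairwise non-proportional non-zero vectors are linearly independent.
It follows that $w$ is a multiple of one of the spanning operators for $n=1$, so that $w^{\otimes n}=c^nR(O)\Pi_N$ for some $c\in\CC$.

If $N\ne0$, then $\Pi w^{\otimes n}=0$.
If $N=0$, then $|c|^2=2^{-t}\|w\|_2^2$.
Now $w$ is an average of phases times $X^xZ^z$, where $x$ and $z$ are independent and uniform in the column space of $(\xi+\eta\,|\,v)$.
Hence $w$ has at most $4^j$ non-zero Pauli coefficients, each of modulus at most $4^{-j}$.
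This gives $|c|\le2^{-j}$.
In both cases, $\|\Pi w^{\otimes n}\|\le D^{-j}$.
\end{proof}

\begin{proposition}\label{prop:middle}
Let $\mu$ be the law of the circuit with fixed gates $K_1,\dots,K_\ell$.
For every symmetric $A$,
\begin{align*}
  J_\mu(A)\ge\Big(1-O\big(2^{7t}\Gamma+2^{2t+4\ell}/D\big)\Big)\,t!\,D^{-t}\,\|\Pi A\Pi\|_2^2 .
\end{align*}
\end{proposition}

\begin{proof}
We may assume that $2^{7t}\Gamma$ and $2^{2t+4\ell}/D$ are at most $1/2$, since the claim is otherwise empty.
The measure $\mu$ is invariant under left and right multiplication by $\Cl_n$, and the range and the kernel of $\Pi$ have no irreducible constituent in common.
So the four blocks of $A$ with respect to $\Pi$ are orthogonal for the form $J_\mu$, and $J_\mu(A)\ge J_\mu(\Pi A\Pi)$.
Assume from now on that $A=\Pi A\Pi$ and $\|A\|_2=1$.

By Eq.~\eqref{eqn:expansion}, $\langle A,U^{\otimes t}\rangle=\langle AW^\dagger,C^{\otimes t}\rangle$.
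Apply Lemma~\ref{lem:clifford average} to $B=AW^\dagger$ and average over $W$.
With $A_O=A^\dagger R(O)AR(O)^\dagger$, this gives
\begin{align}\label{eqn:big sum}
  \Big(1+\frac{2\cdot4^t}D\Big)D^tJ_\mu(A)
  \ge\sum_{O\in O_t}\sum_{\eta,\zeta}\overline{\alpha(\eta)}\,\alpha(O\eta+\zeta)\,
  \tr\Big(A_O\;\EE\big[W_{O\eta}^\dagger\,(\Id-2\Lambda)\,W_{O\eta+\zeta}\big]\Big).
\end{align}
Note that $A_O=A_O\Pi$, and that $A_O$ has trace norm at most $1$.
Expand $\Id-2\Lambda=\Pi_0-2\sum_{v\ne0}\Pi_v$, and sort the terms by the pair $(\zeta,v)$.

For $(\zeta,v)=(0,0)$, the expectation is $\Id$.
Each $O\in S_t$ then contributes exactly $1$, because $A$ and $\alpha$ are symmetric.
By Eqs.~\eqref{eqn:product overlap} and \eqref{eqn:sum over O}, the other elements of $O_t$ together contribute at most $2\,t!\,2^{7t}\Gamma$ in modulus.

Now let $(\zeta\,|\,v)$ have rank $j\ge1$.
Lemma~\ref{lem:words} bounds each trace by $3^\ell D^{-j}$.
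By Eqs.~\eqref{eqn:product overlap} and \eqref{eqn:sum over O}, the sum over $O$ and $\eta$ of the moduli of the amplitudes is at most $2\,t!$.
All these terms together are therefore bounded by
\begin{align*}
  4\,t!\;3^\ell\sum_{j\ge1}2^{j(t+2\ell+1)}D^{-j}=O\big(t!\;2^{t+4\ell}/D\big).
\end{align*}
Inserting these estimates into Eq.~\eqref{eqn:big sum} proves the claim.
\end{proof}

\subsection{Leaving the codes}

We first consider one gate acting on one code.
Let $N\ne0$ be isotropic.
Split $K^{\otimes t}=\sum_\xi\alpha_K(\xi)X^xZ^z$ as $\sum_\sigma K_\sigma$, where $K_\sigma$ collects the terms with $(x,z)$ in the coset $\sigma\in(\FF_2^t/N^\perp)^2$.
The operators $K_\sigma p_N$ map into different syndrome spaces of the code, which are orthogonal.
Hence
\begin{align*}
  \pi_N(\sigma)=\tr\big(p_NK_\sigma^\dagger K_\sigma\big)\big/\tr p_N
\end{align*}
is a probability distribution.
We will use that $\tr(p_NX^xZ^z)/\tr p_N$ equals $1$ if $x,z\in N$, and $0$ otherwise.

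\begin{lemma}\label{lem:syndrome}
The probability of the trivial syndrome satisfies $\pi_N(0)\le\gamma(K)$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{(x,y)\,|\,x\in N^\perp,\ x+y\in N\}$.
This is a self-dual code of length $2t$.
Expanding $K_0$ shows that $\pi_N(0)\le\sum|\alpha_K(\xi)|\,|\alpha_K(\eta)|$, where the sum runs over the $2t\times2$ matrices $\binom{\xi}{\eta}$ with both columns in $\mathcal C$.
The summand is invariant under all permutations of the $2t$ rows.

In a self-dual code, the complement of an information set is again an information set.
After permuting the coordinates, $\mathcal C$ is therefore the graph of some $M\in\GL_t(\FF_2)$.
Lemma~\ref{lem:decay} gives $\pi_N(0)\le\gamma(K)^{r(M)}$.

Suppose that $M\in S_t$.
Then $\mathcal C$ is spanned by $t$ disjoint vectors of weight two.
Every $(x,y)\in\mathcal C$ has $|x|\equiv|y|\bmod4$, so each of these vectors has $|x|=|y|=1$.
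Then $\mathcal C$ contains no vector $(0,y)$ with $y\ne0$, contradicting $N\ne0$.
Hence $r(M)\ge1$.
\end{proof}

A general state does not come with a definite subspace $N$.
We will assign one to it by measuring the projectors $\Pi_v$ one after the other.
This is a standard device for almost commuting operators (cf.\ \cite{ozawa}), and the short proof is given in Appendix~\ref{app:sequential}.

\begin{lemma}\label{lem:sequential}
Let $E_1,\dots,E_m$ be projectors whose commutators have norm at most $\theta$, and let $\rho$ be a state.
There is a random $\omega\in\{0,1\}^m$ such that
\begin{align*}
  \big|\EE[\omega_{i_1}\cdots\omega_{i_s}]-\tr(\rho\,E_{i_1}\cdots E_{i_s})\big|\le3(m+1)\theta
\end{align*}
for all $s\le3$ and all $i_1,\dots,i_s$.
\end{lemma}

\begin{lemma}\label{lem:drift}
Let $V=G^\dagger KG$, with $G\in\Cl_n$ uniformly random. Then
\begin{align*}
  \EE\,V^{\dagger\otimes t}\Lambda\,V^{\otimes t}\le\frac{1+\gamma(K)}2\,\Lambda+O\big(2^{6t}/D\big)\,\Id .
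\end{align*}
\end{lemma}

\begin{proof}
We use Eq.~\eqref{eqn:expansion} with $\ell=1$.
Thus $V^{\otimes t}=\sum_\xi\alpha(\xi)W_\xi$ with $W_\xi=P^xQ^z$, and $\sum_\xi|\alpha(\xi)|\le2^t$.
The first step is to approximate the left-hand side by a cubic polynomial in the $\Pi_v$.

Let $v\ne0$ be isotropic, and let $\xi=(x,z)$ and $\eta=(x',z')$.
Write $\xi\perp v$ if $v\cdot x=v\cdot z=0$.
If this fails, then $W_\xi^\dagger\Pi_vW_\xi$ projects onto a non-trivial syndrome space of the code $\Pi_v$.
That space is determined by the label of $P^{v\cdot x}Q^{v\cdot z}$, and so it is uniformly distributed among $D^2-1$ mutually orthogonal spaces.
Hence $\EE\|\Pi_vW_\xi\psi\|^2\le1/(D^2-1)$ for unit vectors $\psi$, and $\EE[W_\eta^\dagger\Pi_vW_\xi]=O(1/D)$.
Taking adjoints, the same holds if $\eta\not\perp v$.
If $\xi,\eta\perp v$, then
\begin{align*}
  W_\eta^\dagger\Pi_vW_\xi=(-1)^{z'\cdot(x+x')}\,\Pi_v\,P^{x+x'}Q^{z+z'}.
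\end{align*}

Next, we claim that $\EE P^xQ^z=\Pi_x\Pi_z+O(1/D)$ for all $x,z$.
By Eqs.~\eqref{eqn:single pauli} and \eqref{eqn:density}, it suffices to bound $\EE_Q[S_QQ^z]$, where $S_Q=\EE_P(-1)^{[P,Q]}P^x$ and $P,Q$ are independent and uniform.
If $|x|$ is odd, then $S_Q=0$.
Otherwise Parseval's identity gives $\EE_QS_QS_Q^\dagger=D^{-2}\Id$, and so $\|\EE_Q[S_QQ^z]\|\le1/D$ by the Cauchy--Schwarz inequality.

Altogether, $\EE V^{\dagger\otimes t}\Lambda V^{\otimes t}$ is within $O(8^t/D)$ of the operator obtained by substituting $\omega_u=\Pi_u$ in
\begin{align*}
  F(\omega)=\sum_{v\ne0}\ \sum_{\xi,\eta\perp v}(-1)^{z'\cdot(x+x')}\,\overline{\alpha(\eta)}\,\alpha(\xi)\;\omega_v\,\omega_{x+x'}\,\omega_{z+z'}.
\end{align*}
The moduli of the coefficients of $F$ add up to at most $8^t$.

We evaluate $F$ on the indicator function $1_N$ of an isotropic subspace.
For $v\in N\setminus\{0\}$, the inner sum is the probability under $\pi_N$ that $\sigma\perp v$.
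A syndrome $\sigma\ne0$ is orthogonal to at most half of the non-zero vectors in $N$.
So Lemma~\ref{lem:syndrome} yields
\begin{align}\label{eqn:classical drift}
  0\le F(1_N)\le\frac{1+\gamma(K)}2\,(|N|-1),
\end{align}
which holds trivially for $N=0$ as well.

Now fix a state $\rho$.
Apply Lemma~\ref{lem:sequential} to the $\Pi_v$ with $v$ isotropic and non-zero, so that $m<2^t$ and $\theta=2/D$.
Set $\omega_0=1$, and $\omega_u=0$ for non-isotropic $u$.
Then $\omega$ is the indicator function of an isotropic subspace, unless there are $v,w$ with $\omega_v=\omega_w=1$ and with either $v\cdot w=1$, or $v\cdot w=0$ and $\omega_{v+w}=0$.
For each pair, this has probability $O(2^t/D)$, by Eq.~\eqref{eqn:angle} in the first case and by $\Pi_v\Pi_w\le\Pi_{v+w}$ in the second.
So $\omega$ is such an indicator function with probability $1-O(8^t/D)$.
As $|F|\le8^t$ everywhere, Eq.~\eqref{eqn:classical drift} gives
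\begin{align*}
  \mathrm{Re}\,\EE F(\omega)\le\frac{1+\gamma(K)}2\;\EE\sum_{v\ne0}\omega_v+O\big(2^{6t}/D\big).
\end{align*}
By Lemma~\ref{lem:sequential}, the two expectations are within $O(2^{4t}/D)$ of $\tr\big(\rho\,\EE V^{\dagger\otimes t}\Lambda V^{\otimes t}\big)$ and $\tr(\rho\Lambda)$, respectively.
Since $\rho$ was arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:escape}
Let $U$ be the circuit with fixed gates $K_1,\dots,K_\ell$. Then
\begin{align*}
  \big\|\EE\,U^{\dagger\otimes t}(\Id-\Pi)\,U^{\otimes t}\big\|=O\big(2^t\Gamma+\ell\,2^{6t}/D\big).
\end{align*}
The same bound holds with $U$ and $U^\dagger$ exchanged.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:gap}, we may replace $\Id-\Pi$ by $2\Lambda$.
Write $U=CV_\ell\cdots V_1$.
The factor $C^{\otimes t}$ commutes with $\Lambda$.
Apply Lemma~\ref{lem:drift} to $V_\ell,\dots,V_1$ in turn, using that each average is a positive unital map, and finish with $\|\Lambda\|\le2^t$.
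The inverse $U^\dagger$ is distributed as the circuit with gates $K_\ell^\dagger,\dots,K_1^\dagger$, which has the same $\Gamma$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Let $k=3\ell$, and at first hold the single-qubit gates fixed.
The circuit is distributed as a product $U_3U_2U_1$ of three independent circuits of depth $\ell$.
Let $\Gamma_1,\Gamma_2,\Gamma_3$ be their parameters, and put
\begin{align*}
  \delta=2^{7t}(\Gamma_1+\Gamma_2+\Gamma_3)+2^{6t+4\ell}/D .
\end{align*}
Let $A$ be symmetric.
Then $A'=U_3^{\dagger\otimes t}A\,U_1^{\dagger\otimes t}$ is symmetric too, and $\langle A,(U_3U_2U_1)^{\otimes t}\rangle=\langle A',U_2^{\otimes t}\rangle$.
Proposition~\ref{prop:middle}, applied to $U_2$, gives
\begin{align*}
  \EE\,\big|\langle A',U_2^{\otimes t}\rangle\big|^2\ge(1-O(\delta))\,t!\,D^{-t}\;\EE\|\Pi A'\Pi\|_2^2 .
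\end{align*}
Proposition~\ref{prop:escape}, applied to $U_3$ and $U_1$, gives
\begin{align*}
  \EE\|\Pi A'\Pi\|_2^2
  \ge\|A\|_2^2-\EE\big\|(\Id-\Pi)U_3^{\dagger\otimes t}A\big\|_2^2-\EE\big\|A\,U_1^{\dagger\otimes t}(\Id-\Pi)\big\|_2^2
  \ge(1-O(\delta))\|A\|_2^2 .
\end{align*}
By Eq.~\eqref{eqn:haar}, the second moment of $\langle A,U^{\otimes t}\rangle$ is thus at least $(1-O(\delta))J_\Haar(A)$.

Now average over the gates.
We have $\EE\Gamma_i=g^\ell$, where $g=\EE_{K\sim\nu}(1+\gamma(K))/2$.
By Lemma~\ref{lem:decay} and the assumption on $\nu$, $g<1$.
Therefore
\begin{align*}
  J_{\mu_{3\ell}}\ge\Big(1-O\big(2^{7t}g^\ell+2^{6t+4\ell-n}\big)\Big)J_\Haar .
\end{align*}
Choose $\ell=\lceil c_\nu(t+\log(1/\eps))\rceil$, with $c_\nu$ so large that the first error term is at most $\eps/2$.
For $C_\nu$ large enough, the assumption on $n$ makes the second one at most $\eps/2$ and ensures $D\ge2\cdot4^t$, while the assumption on $k$ gives $k\ge3\ell$.
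Finally, the inequality $J_\mu\ge(1-\eps)J_\Haar$ survives multiplication of $U$ by an independent random unitary, because the Haar measure is invariant.
It therefore holds for all $k\ge3\ell$.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:adaptive})]
Defer all measurements to the end.
Every amplitude of the final state is a homogeneous polynomial of degree $t$ in the entries of $U$, and so has the form $\langle A,U^{\otimes t}\rangle$.
By the Main Theorem, each outcome is at least $1-\eps$ times as likely under $\mu_k$ as under the Haar measure.
The two outcome distributions are then within total variation distance $\eps$.
Parallel queries with an ancilla are a special case, which gives the diamond norm bound.
\end{proof}

\subsection{A single layer of $T$ gates is not enough}

One might hope to apply all $k$ gates in parallel, between two random Clifford unitaries.
For diagonal gates, the codes rule this out.

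\begin{proposition}
Let $U=C\Delta C'$, with $C,C'\in\Cl_n$ and a diagonal unitary $\Delta$ drawn from any joint distribution.
Then eight parallel queries distinguish $U$ from a Haar random unitary with advantage $1/2-O(1/D)$.
\end{proposition}

\begin{proof}
Let $v=(1,1,1,1,0,0,0,0)$ and $w=(0,0,0,0,1,1,1,1)$.
The map $O:x\mapsto x+(v\cdot x)w+(w\cdot x)v$ is an involution in $O_8\setminus S_8$.
Prepare a state in the range of $\Pi_v\Pi_w$, apply $U^{\otimes8}$, and measure $R(O)$.

The unitary $C'^{\otimes8}$ preserves the code.
The code lies in the span of the $|F\rangle$ whose columns are orthogonal to $v$ and $w$.
This span is preserved by $\Delta^{\otimes8}$ and fixed pointwise by $R(O)$.
As $C^{\otimes8}$ commutes with $R(O)$, the outcome is always $+1$.

The Haar average of $U^{\dagger\otimes8}R(O)U^{\otimes8}$ is the orthogonal projection of $R(O)$ onto the span of $S_8$.
Distinct elements of $O_8$ have normalized inner product at most $1/D$, so this projection is $O(1/D)$.
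The outcome $+1$ then has probability $1/2+O(1/D)$.
\end{proof}

\section{The connection to stabilizer nullity}\label{sec:lower}

A state has \emph{stabilizer nullity} at most $h$ if it is fixed by $n-h$ independent commuting Pauli operators \cite{beverland}.
Equivalently, it has the form $C(\phi\otimes|0\rangle^{\otimes(n-h)})$ with $C\in\Cl_n$.
A single-qubit gate raises the nullity by at most two, since the stabilizers that commute with $X$ and $Z$ on that qubit survive.
A $T$ gate raises it by at most one.
Theorem~\ref{thm:lower} thus follows from the next statement.

\begin{proposition}
Let $t,\eps,n$ be as in Theorem~\ref{thm:lower}, and let $\psi$ be a random state of nullity at most $h$.
If $\EE|\psi\rangle\langle\psi|^{\otimes t}$ is within trace distance $\eps$ of its Haar value, then $h\ge t/2-O(\sqrt{t\log t})$ and $h\ge\log_2(1/\eps)-O(1)$.
\end{proposition}

\begin{proof}
For the first bound, we may assume that $2h\le t$.
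Let $\mathcal S$ be the set of irreducible representations of $O_t$ that occur in $t$ copies of $h$ qubits.
Let $E$ project onto their isotypic components in $\HH^{\otimes t}$.
The group $O_t$ commutes with $C^{\otimes t}$ and fixes the all-zeros state, so $E\psi^{\otimes t}=\psi^{\otimes t}$.
The Haar average is the normalized projector onto the symmetric subspace, which is at most $t!\,D^{-t}\Id$.
By Eq.~\eqref{eqn:multiplicity}, it passes the test $E$ with probability at most
\begin{align}\label{eqn:acceptance}
  \frac{2\,t!}{|O_t|}\sum_{\tau\in\mathcal S}(\dim\tau)^2 .
\end{align}

The sum is the dimension of the algebra spanned by $O_t$ on $t$ copies of $h$ qubits.
This algebra lies in the commutant of $\Cl_h$.
Since $\Cl_h$ permutes the Pauli basis up to signs, its dimension is at most the number of orbits of $\mathrm{Sp}_{2h}(\FF_2)$ on linear maps $\FF_2^t\to\FF_2^{2h}$.
By Witt's theorem, an orbit is determined by the kernel, of codimension $j\le2h$, and by the induced alternating form on the quotient.
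Thus
\begin{align*}
  \sum_{\tau\in\mathcal S}(\dim\tau)^2\le\sum_{j\le2h}4\cdot2^{j(t-j)}\,2^{j^2/2}\le2^{t^2/2-(t-2h)^2/2+O(t)} .
\end{align*}

The even-weight vectors contain a non-degenerate subspace of dimension $2m\ge t-2$, which carries the quadratic form $|x|/2\bmod2$.
Its isometries, extended by the identity on the orthogonal complement, lie in $O_t$.
Hence $|O_t|\ge|O^\pm_{2m}(\FF_2)|\ge2^{t^2/2-O(t)}$.
So the probability \eqref{eqn:acceptance} is at most $t!\,2^{-(t-2h)^2/2+O(t)}$.
It has to be at least $1-\eps\ge1/2$, which gives the first bound.

For the second bound, we use the six-copy test of Ref.~\cite{gnw}.
The observable $D\,\EE P^{\otimes6}$ has eigenvalues $\pm1$.
Its expectation in $\psi^{\otimes6}$ is $D^{-1}\sum_P\langle\psi|P|\psi\rangle^6$, where the sum runs over labels.
The stabilizers of $\psi$ alone contribute at least $2^{-h}$, whereas the Haar average is $O(1/D)$.
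Therefore $2^{-h}\le2\eps+O(1/D)=O(\eps)$.
\end{proof}

\section{Summary and Outlook}

Interleaved Clifford circuits become approximate unitary $t$-designs after $\Theta(t+\log(1/\eps))$ non-Clifford gates.
This holds for every non-Clifford gate, and equally for states, for parallel queries and for adaptive queries.
For Haar random single-qubit gates, the circuits are thus indistinguishable from Haar random unitaries well before their frame potential has converged \cite{cost}.

Three questions remain.
We have not optimized $C_\nu$, and we do not know the leading constant even for the $T$ gate.
Our argument needs $n$ to be at least proportional to $t$, and it is not clear whether $O(t)$ gates suffice for larger $t$.
Finally, Corollary~\ref{cor:adaptive} does not cover algorithms that query both $U$ and $U^\dagger$, because their amplitudes are not polynomials in $U$ alone.

\appendix

\section{Deferred proofs}

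\subsection{Sequential measurement of almost commuting projectors}\label{app:sequential}

\begin{proof}[Proof of Lemma~\ref{lem:sequential}]
Measure $E_1,\dots,E_m$ on $\rho$ in this order, and let $\omega$ be the string of outcomes.
Let $I=\{i_1,\dots,i_s\}$.
Define $\mathcal M_a(B)=E_aBE_a$ for $a\in I$, and $\mathcal M_a(B)=E_aBE_a+(\Id-E_a)B(\Id-E_a)$ for $a\notin I$.
These maps are contractions in the operator norm, and
\begin{align*}
  \EE[\omega_{i_1}\cdots\omega_{i_s}]=\tr\big(\rho\;\mathcal M_1\circ\dots\circ\mathcal M_m(\Id)\big).
\end{align*}
If $B$ is a product of at most three of the projectors, then $\|E_aB-BE_a\|\le3\theta$.
Moreover,
\begin{align*}
  E_aB-\mathcal M_a(B)&=E_a(E_aB-BE_a) &&(a\in I),\\
  B-\mathcal M_a(B)&=(2E_a-\Id)(E_aB-BE_a) &&(a\notin I).
\end{align*}
By downward induction on $a$, the operator $\mathcal M_a\circ\dots\circ\mathcal M_m(\Id)$ is within $3(m-a+1)\theta$ of the product, in increasing order, of the $E_i$ with $i\in I$ and $i\ge a$.
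Bringing $E_{i_1}\cdots E_{i_s}$ into increasing order costs at most a further $3\theta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{webb} Z. Webb, \emph{The Clifford group forms a unitary 3-design}, Quantum Inf. Comput. \textbf{16} (2016).

\bibitem{zhu} H. Zhu, \emph{Multiqubit Clifford groups are unitary 3-designs}, Phys. Rev. A \textbf{96}, 062336 (2017).

\bibitem{homeopathy} J. Haferkamp, F. Montealegre-Mora, M. Heinrich, J. Eisert, D. Gross, and I. Roth, \emph{Efficient unitary designs with a system-size independent number of non-Clifford gates}, Commun. Math. Phys. \textbf{397} (2023), arXiv:2002.09524.

\bibitem{cost} L. Leone, S. F. E. Oliviero, A. Hamma, J. Eisert, and L. Bittel, \emph{Non-Clifford cost of random unitaries}, arXiv:2505.10110.

\bibitem{adaptive} L. Bittel and L. Leone, \emph{Adaptively secure unitary designs with constant non-Clifford cost}, arXiv:2510.08129.

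\bibitem{optimalT} \emph{Unitary designs with optimal non-Clifford resources and depth}, arXiv:2612.37065.

\bibitem{patarin} J. Patarin, \emph{The ``coefficients H'' technique}, in Selected Areas in Cryptography (2008).

\bibitem{grewal} S. Grewal, V. Iyer, W. Kretschmer, and D. Liang, \emph{Improved stabilizer estimation via Bell difference sampling}, arXiv:2304.13915.

\bibitem{dujmovic} J. Dujmovic, J. Haferkamp, and A. Poremba, \emph{On the pseudorandomness of simple quantum processes}, arXiv:2610.02100.

\bibitem{bravyi} S. Bravyi, D. Browne, P. Calpin, E. Campbell, D. Gosset, and M. Howard, \emph{Simulation of quantum circuits by low-rank stabilizer decompositions}, Quantum \textbf{3}, 181 (2019).

\bibitem{zhang} Y. Zhang, S. Vijay, Y. Gu, and Y. Bao, \emph{Designs from magic-augmented Clifford circuits}, arXiv:2507.02828.

\bibitem{weingarten} \emph{Spectral decomposition of the Clifford-Weingarten calculus with applications to quantum information and many-body physics}, arXiv:2612.25366.

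\bibitem{gnw} D. Gross, S. Nezami, and M. Walter, \emph{Schur-Weyl duality for the Clifford group with applications: Property testing, a robust Hudson theorem, and de Finetti representations}, Commun. Math. Phys. \textbf{385} (2021).

\bibitem{gh} S. Gurevich and R. Howe, \emph{Small representations of finite classical groups}, in Representation Theory, Number Theory, and Invariant Theory, Progr. Math. \textbf{323} (2017).

\bibitem{mg} F. Montealegre-Mora and D. Gross, \emph{Rank-deficient representations in the Theta correspondence over finite fields arise from quantum codes}, arXiv:1906.07230.

\bibitem{mg2} F. Montealegre-Mora and D. Gross, \emph{Duality theory for Clifford tensor powers}, arXiv:2208.01688.

\bibitem{fnw} M. Fannes, B. Nachtergaele, and R. F. Werner, \emph{Finitely correlated states on quantum spin chains}, Commun. Math. Phys. \textbf{144} (1992).

\bibitem{wynerziv} A. D. Wyner and J. Ziv, \emph{A theorem on the entropy of certain binary sequences and applications: Part I}, IEEE Trans. Inf. Theory \textbf{19} (1973).

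\bibitem{bonami} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970).

\bibitem{odonnell} R. O'Donnell, \emph{Analysis of Boolean Functions} (Cambridge University Press, 2014), Chapters 9 and 10.

\bibitem{ozawa} N. Ozawa, \emph{Tsirelson's problem and asymptotically commuting unitary matrices}, J. Math. Phys. \textbf{54} (2013).

\bibitem{beverland} M. Beverland, E. Campbell, M. Howard, and V. Kliuchnikov, \emph{Lower bounds on the non-Clifford resources for quantum computations}, Quantum Sci. Technol. \textbf{5} (2020).

\end{thebibliography}

\end{document}
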